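\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\F{{\mathbf F}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cZ{{\mathcal Z}}
\def\p{{\mathfrak p}}
\def\brho{{\boldsymbol\rho}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
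\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Unbounded cuspidal multiplicities for $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group of type $E_8$ over a number field. We prove that the multiplicities of the cuspidal automorphic representations of $G$ are unbounded. One may prescribe a discrete series representation at each real place, so this holds already for quaternionic modular forms of a fixed weight.

The large multiplicities come from an $L$-packet of seven discrete series representations of $p$-adic $E_8$, indexed by the irreducible representations $\rho$ of $S_5$. We show that, asymptotically in the level, changing the generic member of this packet to the member $\rho$ multiplies the cuspidal multiplicity by $\dim\rho$. This is the factor predicted by the multiplicity formula of Kottwitz and Arthur. The proof rests on the observation that Shintani twisting on $E_8(\F_q)$ does not change stable orbital integrals.
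\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a semisimple group over a number field $F$. For an irreducible unitary representation $\pi$ of $G(\A)$, write $m(\pi)$ for its multiplicity in $L^2_{cusp}(G(F)\backslash G(\A))$. The conjectures of Kottwitz \cite{Kot84} and Arthur \cite{Art89} compute $m(\pi)$ from irreducible representations $\rho_v$ of certain finite groups, attached to the local components $\pi_v$. In the simplest case, that of a stable tempered parameter, the parameter should contribute $\prod_v\dim\rho_v$ to $m(\pi)$.

On $\GL_n$ all multiplicities are at most one. Larger ones were found by Labesse--Langlands \cite{LL} on inner forms of $\SL_2$, and by Blasius \cite{Bla} on $\SL_n$. Gan--Gurevich--Jiang \cite{GGJ} showed that the multiplicities can be unbounded on a single group, namely $G_2$; see also \cite{Gan05}. There the finite group is $S_3$, and the automorphic forms are restrictions of forms in the minimal representation of a quasi-split $\Spin_8$.

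Minimal representations, together with Siegel--Weil theorems for them, remain a principal source of information about cusp forms on exceptional groups. For instance, Pollack \cite{PolSW,PolETF} uses a dual pair in quaternionic $E_8$ to realize quaternionic cusp forms on $G_2$ as theta lifts. Such arguments need a larger ambient group, and so they do not reach the cusp forms on $E_8$ itself. In this paper we study $m(\pi)$ on $E_8$, where the role of $S_3$ is played by the non-solvable group $S_5$.

\subsection{Statement of results}
Let $G$ be an $F$-group of type $E_8$. It is split at every finite place $v$. The unipotent class $E_8(a_7)$ of the dual group gives a packet
\[\{\pi_v(\rho):\rho\in\Irr(S_5)\}\]
of seven discrete series representations of $G(F_v)$, recalled in subsection \ref{subsec:packet}. Let $\Sigma$ be a finite set of finite places, of residue characteristic greater than $5$. For $\brho=(\rho_v)\in\Irr(S_5)^\Sigma$, put $\pi(\brho)=\otimes_{v\in\Sigma}\pi_v(\rho_v)$ and $\dim\brho=\prod_v\dim\rho_v$.

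\begin{theorem}[See section \ref{sec:Main}]\label{thm:intro}
Choose a discrete series representation of $G(F_v)$ at every real place $v$. There are infinitely many irreducible unitary representations $\sigma$ of $G(\A^\Sigma)$, with the chosen real components, for which
\[m(\sigma\otimes\pi(\brho))\geq\dim\brho\qquad\text{for all }\brho\in\Irr(S_5)^\Sigma.\]
In particular $G$ has cuspidal representations of multiplicity at least $6^{|\Sigma|}$, and its cuspidal multiplicities are unbounded.
\end{theorem}

For example, one can take the quaternionic group $G_J$ of \cite{PolSW}, with any quaternionic discrete series \cite{GW} at infinity. One can equally take the split or the definite form of $E_8$.

We deduce the theorem from a sharper statement, Theorem \ref{thm:asymp}. Let $\sigma$ vary in a family that is Steinberg at one place, supercuspidal at a second, and of growing level at a third. Then the identity
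\begin{equation}\label{eqn:ratio}
m(\sigma\otimes\pi(\brho))=\dim\brho\cdot m(\sigma\otimes\pi(\mathbf 1))
\end{equation}
holds up to an error whose \emph{absolute value}, summed over the family, is negligible. The absolute value is the point. Without it, this would be a consequence of the limit multiplicity formula, and would say nothing about any one $\sigma$.

This is less than the full multiplicity formula. We do not determine $m(\sigma\otimes\pi(\mathbf 1))$, and we do not treat non-tempered Arthur packets like those of \cite{GGJ}. We obtain \eqref{eqn:ratio} exactly only for those $\sigma$ that avoid finitely many non-square-integrable local representations; see Theorem \ref{thm:exact}.

The proof has three steps. First, Shintani twisting preserves stable orbital integrals, so that spaces of cusp forms with a Steinberg component give twisting-invariant characters of $E_8(\F_q)$. Second, we cut these spaces down using the Bernstein center. Third, a computation with commuting pairs in $S_5$ forces the relevant multiplicities to form a multiple of the regular representation.

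The use of a Steinberg place to remove endoscopic terms is due to Kottwitz \cite{Kot88}. The second step depends on a recent theorem of Hansen \cite{Han}, a preprint, which we state as Theorem \ref{thm:center}. A link between stability and Lusztig's Fourier transform was found by M\oe glin--Waldspurger \cite{MW} for odd orthogonal groups, and was pursued for other groups in \cite{Lus15,Ciu}. Stability for packets of depth zero supercuspidal representations was studied in \cite{KV,DR}. We do not use the results of these last five papers.

\section{Group theory}\label{sec:groupTheory}
In this section $k$ is a $p$-adic field with $p>5$. It has ring of integers $\cO$, maximal ideal $\p$ and residue field $\F_q$. The group $G$ is split of type $E_8$ over $\cO$. We set $K=G(\cO)$, give $K$ volume $1$, and let $K^+$ be the kernel of $K\to G(\F_q)$.

\subsection{Shintani twisting}
Let $H$ be a connected algebraic group over $\F_q$, with Frobenius map $\Fr$. By Lang's theorem, any $g\in H(\F_q)$ can be written as $g=\Fr(x)x^{-1}$ with $x\in H(\overline{\F}_q)$. Put
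\[N(g)=x^{-1}\Fr(x)=x^{-1}gx.\]
The following lemma is standard.

\begin{lemma}\label{lem:twist}
The map $N$ defines a permutation of the conjugacy classes of $H(\F_q)$ that preserves their sizes. It commutes with homomorphisms of connected $\F_q$-groups.
\end{lemma}
\begin{proof}
If $z$ commutes with $g$, then so does $\Fr(z)$, and
\[\Fr(x^{-1}zx)=x^{-1}g^{-1}\Fr(z)gx=x^{-1}\Fr(z)x.\]
Hence $N(g)\in H(\F_q)$, and conjugation by $x$ identifies the centralizers of $g$ and $N(g)$ in $H(\F_q)$. The element $x$ is unique up to right multiplication by $H(\F_q)$, and conjugating $g$ by $a\in H(\F_q)$ replaces $x$ by $ax$. Thus $N$ is well defined on classes. By symmetry, so is the inverse map $x^{-1}\Fr(x)\mapsto\Fr(x)x^{-1}$. The last assertion is clear.
\end{proof}

For a class function $\theta$ on $H(\F_q)$, set $\Sh\theta=\theta\circ N$. By the lemma, $\Sh$ is a unitary operator.

\subsection{The family attached to $S_5$}\label{subsec:family}
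For $x\in S_5$, let $Z(x)$ be its centralizer. There are $39$ conjugacy classes of pairs $(x,\alpha)$ with $\alpha\in\Irr(Z(x))$. They index a family $\cF=\{\chi_{(x,\alpha)}\}$ of unipotent characters of $G(\F_q)$ \cite{Lus84}. Put $\lambda(x,\alpha)=\alpha(x)/\alpha(1)$. This is the scalar by which $x$ acts in $\alpha$.

The following facts can be read from the tables in \cite[Appendix]{Lus84} or \cite[Section 13.9]{Car}. By the principal series we mean the constituents of the representation induced from the trivial character of a Borel subgroup.

\begin{proposition}[Lusztig]\label{prop:table}
There are $19$ pairs with $\lambda=1$. Seventeen of them label the members of $\cF$ in the principal series. The other two label cuspidal characters. They are $(1,\sgn)$ and $(t,\epsilon)$, where $t=(12)(34)$ and $\epsilon$ is a one-dimensional character of the dihedral group $Z(t)$.
\end{proposition}

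Lusztig's Fourier matrix is the Hermitian matrix
\[\{(x,\alpha),(y,\beta)\}=\frac{1}{|Z(x)||Z(y)|}\sum_{g\in S_5,\ gyg^{-1}\in Z(x)}\alpha(gyg^{-1})\overline{\beta(g^{-1}xg)},\]
and the almost characters are $R_{(y,\beta)}=\sum_{(x,\alpha)}\{(y,\beta),(x,\alpha)\}\chi_{(x,\alpha)}$.

\begin{theorem}[Asai \cite{Asa}, Shoji \cite{Sho}]\label{thm:asai}
The function $R_{(y,\beta)}$ is an eigenvector of $\Sh$. If $\lambda(y,\beta)\neq1$, then its eigenvalue is different from $1$.
\end{theorem}

For a class function $\Theta$ on $G(\F_q)$, and commuting elements $x,y\in S_5$, define
\[\Phi_\Theta(x,y)=\sum_{\alpha\in\Irr(Z(x))}\langle\Theta,\chi_{(x,\alpha)}\rangle\,\alpha(y).\]
This function is invariant under simultaneous conjugation of $x$ and $y$.

\begin{lemma}\label{lem:Phi}
If $\Sh\Theta=\Theta$, then $\Phi_\Theta(xy,y)=\Phi_\Theta(x,y)$. In particular, $\Phi_\Theta(x,y)=\Phi_\Theta(1,y)$ whenever $x$ is a power of $y$.
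\end{lemma}
\begin{proof}
From the definitions,
\[\langle\Theta,R_{(y,\beta)}\rangle=\sum_{(x,\alpha)}\langle\Theta,\chi_{(x,\alpha)}\rangle\{(x,\alpha),(y,\beta)\}=\frac{1}{|Z(y)|}\sum_{x\in Z(y)}\Phi_\Theta(x,y)\overline{\beta(x)}.\]
As $\Sh$ is unitary, Theorem \ref{thm:asai} shows that this vanishes unless $y$ acts trivially in $\beta$. So the class function $\Phi_\Theta(\cdot,y)$ on $Z(y)$ factors through $Z(y)/\langle y\rangle$.
\end{proof}

\subsection{The packet attached to $E_8(a_7)$}\label{subsec:packet}
Let $u\in\widehat G=E_8(\C)$ lie in the distinguished unipotent class $E_8(a_7)$, and let $\iota:\SL_2(\C)\to\widehat G$ be an associated homomorphism. The centralizer of $\iota$ is $S_5$. Put $s=\iota(\diag(q^{1/2},q^{-1/2}))$.

By Kazhdan--Lusztig \cite{KL}, the square-integrable subquotients of the unramified principal series with Satake parameter $s$ are indexed by those $\rho\in\Irr(S_5)$ that occur in the cohomology $H^*(X_u)$ of the Springer fiber. These are the six $\rho\neq\sgn$. Call the representations $\pi(\rho)$. The seventh member of Lusztig's packet \cite{Lus95} is the irreducible supercuspidal representation
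\[\pi(\sgn)=\text{c-Ind}_K^{G(k)}\chi_{(1,\sgn)}.\]

Write $d(\pi)$ for the formal degree of an irreducible unitary representation $\pi$. We set $d(\pi)=0$ if $\pi$ is not square-integrable.

\begin{proposition}\label{prop:packet}
Let $\rho\in\Irr(S_5)$.
\begin{enumerate}
\item One has $d(\pi(\rho))=\dim\rho\cdot d(\pi(1))$.
\item The representation $\pi(\rho)^{K^+}$ of $G(\F_q)$ contains $\chi_{(1,\rho)}$ once, and contains no other member of $\cF$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first part is a case of the main theorem of Reeder \cite{Ree}. The second part is also known, and we recall the reason.

By \cite{MP}, one has $\pi(\sgn)^{K^+}=\chi_{(1,\sgn)}$, and for $\rho\neq\sgn$ all constituents of $\pi(\rho)^{K^+}$ lie in the principal series. In the latter case, the corresponding representation of the Weyl group is $\Hom_{S_5}(\rho,H^*(X_u))$, twisted by the sign character \cite{Ree}. The untwisted module contains the Springer representation $E(u,\rho)$ once. Its other constituents are Springer representations of strictly larger unipotent classes \cite{BM}, and none of these belongs to $\cF$ \cite[Sections 13.2, 13.3]{Car}. The representations $E(u,\rho)$ are
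\[\phi_{4480,16},\quad\phi_{5670,18},\quad\phi_{4536,18},\quad\phi_{1680,22},\quad\phi_{1400,20},\quad\phi_{70,32},\]
and $E(u,\rho)$ has the label $(1,\rho)$. Finally, twisting by the sign character preserves the set of $17$ Weyl group characters in $\cF$. Their degrees are distinct, so it fixes each of them.
\end{proof}

\section{General facts about stability and the trace formula}
We collect here the results from harmonic analysis that will be used. A test function on a $p$-adic group is called \emph{unstable} if its stable orbital integrals vanish at all regular semisimple elements.

\subsection{The Bernstein center}\label{subsec:center}
Keep the notation of section \ref{sec:groupTheory}. Fargues--Scholze \cite[Section I.9]{FS} attach a semisimple parameter $\varphi_\pi:W_k\to\widehat G$ to each irreducible representation $\pi$ of $G(k)$. (We identify $\overline{\Q}_\ell$ with $\C$.) The construction applies to all reductive groups. It is compatible with parabolic induction, with twisting by characters, and with class field theory for tori.

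They also construct a homomorphism from a $\C$-algebra $\cZ$ to the Bernstein center of $G(k)$. Elements of $\cZ$ define functions on the set of conjugacy classes of semisimple parameters, and these functions separate points. An element $z$ acts on $\pi$ by the scalar $z(\varphi_\pi)$.

\begin{theorem}[Hansen \cite{Han}]\label{thm:center}
If $z\in\cZ$ and $f\in C_c^\infty(G(k))$ is unstable, then $z*f$ is unstable.
\end{theorem}

Let $\varphi_s$ be the unramified parameter taking Frobenius to $s$. Let $\cB$ be the set of irreducible unitary $\pi$ with $\pi^{K^+}\neq0$ and $\varphi_\pi=\varphi_s$. Let $\cD\subseteq\cB$ be the subset of square-integrable representations. We will not need to know the members of $\cB$, beyond the following lemma. In particular, we do not assume that $\pi(\sgn)\in\cB$.

\begin{lemma}\label{lem:block}
The set $\cB$ is finite, and $\pi(\rho)\in\cD$ for $\rho\neq\sgn$. If $\pi\in\cD$ is not one of the seven $\pi(\rho)$, then $\pi^{K^+}$ contains neither $\chi_{(1,\sgn)}$ nor any member of the principal series.
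\end{lemma}
\begin{proof}
Only finitely many Bernstein components contain representations with $K^+$-fixed vectors. Fix one, with cuspidal datum $(L,\tau)$. Twisting $\tau$ by an unramified character multiplies $\varphi_\tau(\mathrm{Frob})$ by a central element of $\widehat L$. The adjoint representation of $\widehat G$ is faithful, so only finitely many twists have the same eigenvalues there as $s$. Thus the members of $\cB$ have finitely many cuspidal supports, and $\cB$ is finite.

For a representation with Iwahori-fixed vectors, $\varphi_\pi$ is given by the Satake parameter. So the members of $\cD$ with such vectors are exactly the six $\pi(\rho)$ with $\rho\neq\sgn$. Now if $\pi^{K^+}$ contains a member of the principal series, then $\pi$ has Iwahori-fixed vectors. If it contains $\chi_{(1,\sgn)}$, then $\pi=\pi(\sgn)$ by Frobenius reciprocity.
\end{proof}

\subsection{The simple trace formula}
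From now on $G$ is a group of type $E_8$ over the number field $F$. It is simply connected, with trivial center. Local objects at a place $v$ get a subscript $v$. Test functions are smooth and compactly supported, and are finite under a maximal compact subgroup.

Fix distinct finite places $v_0,v_1$ outside $\Sigma$, and a supercuspidal representation $\delta_1$ of $G(F_{v_1})$. Let $f_1$ be a matrix coefficient with trace $1$ on $\delta_1$ and trace $0$ on all other irreducible representations. Let $f_0$ be the Euler--Poincar\'e function on $G(F_{v_0})$ \cite[Section 2]{Kot88}. The rank of $G$ is even, so $f_0$ has trace $1$ on the trivial and the Steinberg representations. It has trace $0$ on the other irreducible unitary representations. Both $f_0(1)$ and $f_1(1)$ are positive.

By strong approximation, an automorphic representation that is trivial at $v_0$ is trivial. Hence $f_0\otimes f_1$ selects exactly the automorphic representations with $\pi_{v_0}=\St$ and $\pi_{v_1}=\delta_1$.

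\begin{theorem}[Arthur, Kottwitz]\label{thm:TF}
Let $f=\otimes f_v$ be a test function with $f_{v_0}=f_0$ and $f_{v_1}=f_1$, and put $T(f)=\sum_\pi m(\pi)\tr\pi(f)$.
\begin{enumerate}
\item One has $T(f)=\sum_\gamma\vol(G_\gamma(F)\backslash G_\gamma(\A))\,O_\gamma(f)$. The sum is over the elliptic semisimple conjugacy classes in $G(F)$, and $O_\gamma$ is the orbital integral.
\item If $f_v$ is unstable for some finite place $v$, then $T(f)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first part is the simple trace formula of \cite[Section 7]{Art88}. It applies because $f_1$ is supercuspidal and the orbital integrals of $f_0$ vanish off the elliptic semisimple set.

By \cite[Section 9]{Kot86}, the right-hand side is a sum of $\kappa$-orbital integrals. As in \cite[Section 5]{Kot88}, the factor $f_0$ makes the terms with $\kappa\neq1$ vanish. Each remaining term is a product of local stable orbital integrals at a semisimple element. Such integrals vanish on unstable functions, even when the element is singular \cite[Section 3]{Kot88}. This gives the second part.
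\end{proof}

\begin{corollary}\label{cor:stable}
Let $v\in\Sigma$, and let $\sigma$ be an irreducible unitary representation of $G(\A^v)$ with $\sigma_{v_0}=\St$ and $\sigma_{v_1}=\delta_1$. If $f\in C_c^\infty(G(F_v))$ is unstable, then
\[\sum_\pi m(\sigma\otimes\pi)\tr\pi(f)=0,\]
where $\pi$ runs over the irreducible unitary representations of $G(F_v)$.
\end{corollary}
\begin{proof}
The sum is finite, by Harish-Chandra's finiteness theorem for automorphic forms. Apply Theorem \ref{thm:TF}(2) to $f\otimes f_0\otimes f_1\otimes f'$, where $f'$ is any test function on $G(\A^{v,v_0,v_1})$. The resulting identity converges absolutely, because test functions are of trace class on the cuspidal spectrum. Linear independence of unitary characters \cite[Lemma 6.1]{LL} now isolates $\sigma$.
\end{proof}

\subsection{Limit multiplicities}\label{subsec:limit}
Let $S$ consist of $\Sigma$, $v_0$, $v_1$ and the real places. Fix a finite place $w\notin S$, and let $K_w(n)$ be the principal congruence subgroup of level $\p_w^n$. Define a test function $h_n$ on $G(\A^S)$ as follows.
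\begin{enumerate}
\item At $w$ it is the characteristic function of $K_w(n)$.
\item At the other finite places it is the characteristic function of a fixed compact open subgroup.
\item At the complex places, if there are any, it is a fixed function $b^**b$ with $\|b\|_2=1$.
\end{enumerate}
Thus $h_n(1)=1$. For an irreducible unitary representation $\eta$ of $G(\A^S)$, put
\[W_n(\eta)=\tr\eta(h_n)\geq0.\]
When $F$ is totally real, $W_n(\eta)$ is the dimension of the space of vectors of the given level, multiplied by the volume of the level subgroup. For each fixed $\eta$ one has $W_n(\eta)\to0$, since the character of $\eta_w$ is locally integrable.

Let $H$ be the product of the groups $G(F_v)$ over the real places and the places of $\Sigma$. Put $c=\vol(G(F)\backslash G(\A))f_0(1)f_1(1)>0$. For an irreducible unitary representation $\Pi$ of $H$, set
\[\nu_n(\Pi)=c^{-1}\sum_\eta W_n(\eta)\,m(\Pi\otimes\St\otimes\delta_1\otimes\eta).\]
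The next result is a form of the limit multiplicity formula of DeGeorge--Wallach \cite{DW} and Clozel \cite{Clo}. We include the usual argument.

\begin{proposition}\label{prop:limit}
For every $\Pi$, one has $\nu_n(\Pi)\to d(\Pi)$ as $n\to\infty$.
\end{proposition}
\begin{proof}
Let $h$ be a test function on $H$, and apply Theorem \ref{thm:TF}(1) to $h\otimes f_0\otimes f_1\otimes h_n$. If $\gamma$ contributes, the characteristic polynomial of $\mathrm{Ad}(\gamma)$ lies in a finite set that is independent of $n$. It is also congruent to $(X-1)^{248}$ modulo $\p_w^n$. As $\gamma$ is semisimple, this forces $\gamma=1$ once $n$ is large. Therefore
\begin{equation}\label{eqn:planch}
\sum_\Pi\nu_n(\Pi)\tr\Pi(h)=h(1)\qquad\text{for }n\geq n_0(h).
\end{equation}

Fix $\Pi$, and a unit vector $\xi$ in it that is finite under a maximal compact subgroup. Put $e(g)=\langle\Pi(g)\xi,\xi\rangle$. Let $0\leq\psi\leq1$ be a test function that is bi-invariant under that subgroup, with $\psi(1)=1$. Set $a=\psi\overline e$ and $I=\int_H\psi|e|^2$. Then $\langle\Pi(a)\xi,\xi\rangle=I$ and $\|a\|_2^2\leq I$. For $h=a^**a$ all terms in \eqref{eqn:planch} are nonnegative, and we get $\nu_n(\Pi)I^2\leq I$ for large $n$. Letting $\psi$ increase to $1$ gives
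\[\limsup_n\nu_n(\Pi)\leq d(\Pi).\]
This proves the proposition if $\Pi$ is not square-integrable.

If $\Pi$ is square-integrable, take $h$ to be a pseudo-coefficient \cite{CD,SS}. Then $h(1)=d(\Pi)$ and $\tr\Pi(h)=1$. The other representations on which $h$ has nonzero trace are finite in number and non-tempered. Their contribution to \eqref{eqn:planch} tends to $0$ by what we just proved.
\end{proof}

\section{Shintani twisting and cusp forms}
In this section we obtain linear relations among cuspidal multiplicities, and then solve them.

\subsection{Twisting preserves stable orbital integrals}
We return for a moment to the notation of section \ref{sec:groupTheory}. For a class function $\theta$ on $G(\F_q)$, let $f_\theta$ be its inflation to $K$, extended by zero to $G(k)$.

\begin{proposition}\label{prop:key}
The function $f_\theta-f_{\Sh\theta}$ is unstable.
\end{proposition}
\begin{proof}
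Let $P$ be the map from $G$ to affine $8$-space given by the characters of the fundamental Weyl modules. It is defined over $\cO$ and is invariant under conjugation. On regular semisimple elements of $G(k)$, its fibers are the stable conjugacy classes. By the Weyl integration formula, a function $f$ is unstable if the pushforward $P_*(f\,dg)$ is zero. So it suffices to prove that
\begin{equation}\label{eqn:count}
\sum_{g\in G(\cO/\p^j),\ P(g)=y}\theta(\overline g)=\sum_{g\in G(\cO/\p^j),\ P(g)=y}\theta(N(\overline g))
\end{equation}
for all $j\geq1$ and $y\in(\cO/\p^j)^8$. Here $\overline g$ is the image of $g$ in $G(\F_q)$.

Let $G_j$ be the Greenberg transform of $G$ over $\cO/\p^j$. It is a connected algebraic group over $\F_q$, with
\[G_j(\F_q)=G(\cO/\p^j),\qquad G_j(\overline{\F}_q)=G(\cO^{nr}/\p^j),\]
where $\cO^{nr}$ is the ring of integers of the maximal unramified extension of $k$. By Lemma \ref{lem:twist}, the map $N$ for $G_j$ permutes the conjugacy classes of $G(\cO/\p^j)$, preserves their sizes, and commutes with reduction. Moreover $N(g)$ is conjugate to $g$ in $G(\cO^{nr}/\p^j)$, so that $P(N(g))=P(g)$. Summing class by class gives \eqref{eqn:count}.
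\end{proof}

\subsection{Balanced vectors}
Fix $v\in\Sigma$. For a vector $a\in\R^{\cB_v}$, let $\Theta_a$ be the class function
\[\Theta_a(g)=\sum_{\pi\in\cB_v}a(\pi)\tr\big(g\mid\pi^{K_v^+}\big)\]
on $G(\F_q)$. We call $a$ \emph{balanced} if $\Sh\Theta_a=\Theta_a$. The balanced vectors form a linear subspace.

\begin{proposition}\label{prop:balanced}
Let $\sigma$ be as in Corollary \ref{cor:stable}. Then the vector $a(\pi)=m(\sigma\otimes\pi)$ is balanced.
\end{proposition}
\begin{proof}
There are finitely many $\pi$ with $\pi^{K_v^+}\neq0$ and $m(\sigma\otimes\pi)\neq0$. Choose $z\in\cZ$ that equals $1$ at $\varphi_s$, and vanishes at those parameters of these $\pi$ that differ from $\varphi_s$. By Proposition \ref{prop:key} and Theorem \ref{thm:center}, the function $z*(f_\theta-f_{\Sh\theta})$ is unstable for every $\theta$. Corollary \ref{cor:stable} gives
\[\sum_{g\in G(\F_q)}\big(\theta(g)-\Sh\theta(g)\big)\Theta_a(g)=0.\]
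Since $N$ permutes the classes and preserves their sizes, this says that $\Theta_a$ is invariant.
\end{proof}

\begin{corollary}\label{cor:degree}
The vector of formal degrees $(d(\pi))_{\pi\in\cB_v}$ is balanced.
\end{corollary}
\begin{proof}
Apply subsection \ref{subsec:limit} with $\{v\}$ in place of $\Sigma$. Every real form of $E_8$ has discrete series, so we may choose a discrete series representation $\delta_\R$ at the real places. The vector $(\nu_n(\delta_\R\otimes\pi))_{\pi\in\cB_v}$ is a convergent sum of balanced vectors, hence is balanced. By Proposition \ref{prop:limit}, it converges to a positive multiple of $(d(\pi))_\pi$.
\end{proof}

\subsection{A computation in $S_5$}
We now determine the balanced vectors on the packet. The subscript $v$ is omitted.

\begin{proposition}\label{prop:S5}
One has $\pi(\sgn)\in\cD$. If $a$ is balanced and supported on $\cD$, then
\[a(\pi(\rho))=\dim\rho\cdot a(\pi(1))\qquad\text{for all }\rho\in\Irr(S_5).\]
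\end{proposition}
\begin{proof}
Let $a$ be balanced and supported on $\cD$, and extend it by zero to all representations. Write $a(x,\alpha)=\langle\Theta_a,\chi_{(x,\alpha)}\rangle$ and $\Phi=\Phi_{\Theta_a}$. Propositions \ref{prop:table} and \ref{prop:packet}(2), together with Lemma \ref{lem:block}, give
\begin{align}
a(1,\rho)&=a(\pi(\rho))&&\text{for all }\rho,\label{eqn:a1}\\
a(x,\alpha)&=0&&\text{if }x\neq1,\ \lambda(x,\alpha)=1\text{ and }(x,\alpha)\neq(t,\epsilon).\label{eqn:a2}
\end{align}

We first take $a$ to be the vector of formal degrees, as Corollary \ref{cor:degree} allows. Then all $a(x,\alpha)$ are nonnegative, and $a(x,\alpha)=0$ only if $\chi_{(x,\alpha)}$ occurs in no member of $\cD$. We claim that $a(x,\alpha)=0$ whenever $x$ has prime order. Put $d_1=d(\pi(1))$, and consider the classes in turn.

\begin{enumerate}
\item Let $r=(12)$. By Lemma \ref{lem:Phi} and \eqref{eqn:a2},
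\[\Phi(1,r)=\Phi(r,r)=-\sum_\alpha a(r,\alpha)\alpha(1)\leq0.\]
On the other hand, the regular character vanishes at $r$. So \eqref{eqn:a1} and Proposition \ref{prop:packet}(1) give
\[\Phi(1,r)=d_1\sum_{\rho\neq\sgn}\rho(1)\rho(r)-a(\pi(\sgn))=d_1-a(\pi(\sgn)).\]
Hence $a(\pi(\sgn))>0$, that is, $\pi(\sgn)\in\cD$. It follows that $\Phi(1,\cdot)$ is $d_1$ times the regular character. Thus $\Phi(1,y)=0$ for all $y\neq1$. The first display now shows that all $a(r,\alpha)$ vanish.

\item Let $t=(12)(34)$. By Lemma \ref{lem:Phi} and the previous case, $\Phi(t,r)=\Phi((34),r)=0$. By \eqref{eqn:a2}, the only characters of $Z(t)$ that can contribute to $\Phi(t,\cdot)$ are $\epsilon$ and the two-dimensional character $\alpha_2$. Since $\alpha_2(r)=0$ and $\epsilon(r)\neq0$, we get $a(t,\epsilon)=0$. Then $-2a(t,\alpha_2)=\Phi(t,t)=\Phi(1,t)=0$.

\item Let $x$ have order $\ell\in\{3,5\}$. For $1\leq j<\ell$, the element $x$ is a power of $x^j$. So $\Phi(x,x^j)=\Phi(1,x^j)=0$. By \eqref{eqn:a2}, only pairs with $\lambda(x,\alpha)\neq1$ contribute, and therefore
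\[0=\sum_{j=1}^{\ell-1}\Phi(x,x^j)=-\sum_\alpha a(x,\alpha)\alpha(1).\]
Again all $a(x,\alpha)$ vanish.
\end{enumerate}

This proves the claim. Consequently, if $x$ has prime order, then no $\chi_{(x,\alpha)}$ occurs in any member of $\cD$.

Now let $a$ be an arbitrary balanced vector supported on $\cD$. By the last sentence, $\Phi(x,\cdot)=0$ for all $x$ of prime order. Every $y\neq1$ has a power $x$ of prime order, so Lemma \ref{lem:Phi} gives $\Phi(1,y)=\Phi(x,y)=0$. By \eqref{eqn:a1}, the class function $\sum_\rho a(\pi(\rho))\rho$ is then a multiple of the regular character of $S_5$.
\end{proof}

\begin{corollary}\label{cor:approx}
There is a constant $C_v$ such that, for every balanced vector $a$ and every $\rho$,
\[|a(\pi_v(\rho))-\dim\rho\cdot a(\pi_v(1))|\leq C_v\sum_{\pi\in\cB_v\setminus\cD_v}|a(\pi)|.\]
\end{corollary}
\begin{proof}
Consider the linear form on the left, restricted to the space of balanced vectors. By Proposition \ref{prop:S5}, it vanishes on the common kernel of the coordinates $a(\pi)$ with $\pi\notin\cD_v$. Hence it is a linear combination of those coordinates.
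\end{proof}

\section{Main theorems}\label{sec:Main}
We now combine the places of $\Sigma$. Let $\cN$ be the finite set of representations $\otimes_{v\in\Sigma}\pi_v$, with $\pi_v\in\cB_v$, that are not square-integrable.

\subsection{The formula for a single representation}

\begin{theorem}\label{thm:exact}
There is a constant $C$, depending only on $\Sigma$, with the following property. Let $\sigma$ be an irreducible unitary representation of $G(\A^\Sigma)$ with $\sigma_{v_0}=\St$ and $\sigma_{v_1}=\delta_1$. Then for every $\brho$,
\[\big|m(\sigma\otimes\pi(\brho))-\dim\brho\cdot m(\sigma\otimes\pi(\mathbf1))\big|\leq C\sum_{\pi\in\cN}m(\sigma\otimes\pi).\]
In particular, \eqref{eqn:ratio} holds if no $\sigma\otimes\pi$ with $\pi\in\cN$ is cuspidal automorphic.
\end{theorem}
\begin{proof}
Enumerate $\Sigma$ as $u_1,\ldots,u_r$. Let $\brho_j$ agree with $\brho$ at $u_1,\ldots,u_j$ and be trivial at the other places. Apply Proposition \ref{prop:balanced} and Corollary \ref{cor:approx} at $u_j$, with the components of $\sigma\otimes\pi(\brho_j)$ at all other places held fixed. Every $\pi_v(\rho)$ lies in $\cB_v$, so the error terms are indexed by members of $\cN$. We obtain
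\[\big|m(\sigma\otimes\pi(\brho_j))-\dim\rho_{u_j}\cdot m(\sigma\otimes\pi(\brho_{j-1}))\big|\leq C_{u_j}\sum_{\pi\in\cN}m(\sigma\otimes\pi).\]
The theorem follows by induction on $j$, with $C=6^{r}\sum_jC_{u_j}$.
\end{proof}

\subsection{The formula in families}
Fix a discrete series representation $\delta_\R$ at the real places. For $\eta$ as in subsection \ref{subsec:limit}, put
\[\sigma_\eta=\delta_\R\otimes\St\otimes\delta_1\otimes\eta,\qquad m_\eta(\brho)=m(\sigma_\eta\otimes\pi(\brho)).\]
The total failure of \eqref{eqn:ratio} for $\sigma_\eta$ is measured by
\[E(\eta)=\sum_\brho\big|m_\eta(\brho)-\dim\brho\cdot m_\eta(\mathbf1)\big|.\]

\begin{theorem}\label{thm:asymp}
As $n\to\infty$, the sum $\sum_\eta W_n(\eta)\,m_\eta(\mathbf1)$ tends to a positive limit, while
\[\sum_\eta W_n(\eta)\,E(\eta)\longrightarrow0.\]
\end{theorem}
\begin{proof}
The first sum is $c\,\nu_n(\delta_\R\otimes\pi(\mathbf1))$. By Proposition \ref{prop:limit}, it tends to $c\,d(\delta_\R\otimes\pi(\mathbf1))>0$. By Theorem \ref{thm:exact}, the second sum is at most
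\[7^{|\Sigma|}\,C\,c\sum_{\pi\in\cN}\nu_n(\delta_\R\otimes\pi).\]
The set $\cN$ is finite and its members have formal degree $0$. So this bound tends to $0$, again by Proposition \ref{prop:limit}.
\end{proof}

Finally, we deduce the theorem stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $\delta_\R$ be the chosen representation at the real places. By Theorem \ref{thm:asymp}, the sum
\[\sum_\eta W_n(\eta)\left(\tfrac12m_\eta(\mathbf1)-E(\eta)\right)\]
has a positive limit. Each individual term tends to $0$. Hence there are infinitely many $\eta$ with $E(\eta)<\frac12m_\eta(\mathbf1)$. For such an $\eta$ one has $m_\eta(\mathbf1)\geq1$, and for every $\brho$,
\[m_\eta(\brho)>\left(\dim\brho-\tfrac12\right)m_\eta(\mathbf1)\geq\dim\brho-\tfrac12.\]
As $m_\eta(\brho)$ is an integer, it is at least $\dim\brho$. So the representations $\sigma=\sigma_\eta$ have the required property. Taking every $\rho_v$ to be the six-dimensional irreducible representation of $S_5$ gives multiplicity at least $6^{|\Sigma|}$, and $\Sigma$ may be as large as we like.
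\end{proof}

\end{document}
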